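\documentclass[11pt]{amsart}
\title[Definable subcategories over special biserial algebras]{Fractional Brauer graph algebras beyond the domestic case: definable subcategories and decidability for special biserial algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Ex1}[Thm]{Example}

\newcommand{\F}{\mathscr{F}}
\newcommand{\X}{\mathscr{X}}
\newcommand{\K}{k[t,t^{-1}]}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Zg}{\mathrm{Zg}}

\begin{document}

\begin{abstract}
Li and Liu determined which fractional Brauer graph algebras of type MS are representation-finite or domestic, and described their AR-components. We study the module categories of all these algebras, and more generally of all special biserial algebras, with no assumption on growth. We first show that every finitely presented functor over a string algebra has a finite filtration by functors of two explicit kinds. From this we classify the definable subcategories, that is, the closed subsets of the Ziegler spectrum, and we determine the points of the spectrum up to topological indistinguishability. Finally, we prove that the first-order theory of modules over a special biserial algebra over a computable algebraically closed field is decidable, as Prest's conjecture predicts.
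\end{abstract}

\maketitle

\section{Introduction}

Fractional Brauer graph algebras of type MS (abbr. $f_{ms}$-BGAs) were introduced by Li and Liu as a generalization of Brauer graph algebras. They are self-injective and special biserial, so their finite dimensional modules are described by strings and bands. The representation type of the algebra $A_E$ can be read from the fundamental group $\Pi(E)$ of its defining fractional Brauer graph (abbr. $f_{ms}$-BG) $E$.

\begin{Thm}{\rm(cf. \cite{LL})}\label{LL}
Let $E$ be a finite connected $f_{ms}$-BG and let the base field be algebraically closed. The algebra $A_E$ is representation-finite exactly when $\Pi(E)\cong\mathbb{Z}$, and domestic exactly when $\Pi(E)$ is isomorphic to $\mathbb{Z}^2$ or to $\langle a,b\mid a^2=b^2\rangle$.
\end{Thm}

In these two cases Li and Liu also determine the Auslander-Reiten components (abbr. AR-components), making explicit a general result of Erdmann and Skowro\'nski \cite{ES}. However, the AR-quiver of an algebra $A$ only records the simple objects of the category $\F$ of finitely presented functors on $\mathrm{mod}A$, and the extensions between them. To see how modules in different components approximate each other, and to reach infinite dimensional modules, one needs all Serre subcategories of $\F$. These correspond to the definable subcategories of $\mathrm{Mod}A$, and to the closed subsets of the Ziegler spectrum \cite{Z}. Their classification is closely related to Prest's conjecture that a finite dimensional algebra has a decidable theory of modules if and only if it is not wild \cite[Chapter 17]{P1}.

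Much is known for domestic algebras. The Ziegler spectra of tame hereditary algebras were found by Prest \cite{P2} and Ringel \cite{R3}. For domestic string algebras, Puninski and Prest \cite{PP2} proved that Ringel's list \cite{R2} of indecomposable pure-injective modules is complete, and the topology is studied in \cite{BP,LPP}. Decidability is known for the four subspace problem \cite{Ba}, for tame hereditary algebras (see \cite[Chapter 17]{P1}) and, by work of Gregory \cite{G}, for tubular algebras. For non-domestic string algebras the usual induction on Krull-Gabriel dimension is unavailable, since this dimension is undefined \cite{S}, and there can be superdecomposable pure-injective modules \cite{Pu}. We know of no non-domestic string algebra for which either problem had been solved. Here we solve both for all special biserial algebras.

The main tool is a structure theorem for $\F$. A {\it cell functor} records the occurrences of a given finite word in a module. A {\it band functor} is obtained from a pair of subfunctors of the forgetful functor on $\K$-modules by letting $t$ act as the shift along a band. Precise definitions are given in Section 2.

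\begin{Thm}{\rm(see Theorem \ref{filtration})}
Over a string algebra, every finitely presented functor has a finite filtration whose factors are cell functors or band functors.
\end{Thm}

The proof rests on a dimension count. We intersect a given subfunctor of the forgetful functor with the one attached to a word $c$ of large length $n$. The intersection is generated in a module of dimension $n+O(1)$. Such a module has room for only one occurrence of $c$, unless $c$ has a short period.

The first application is to definable subcategories. To a non-periodic word $w$, finite or infinite, we attach a string module $N_w$, completed along certain periodic ends as in \cite{R2}. To a band $B$ and a $\K$-module $V$ we attach the band module $M(B,V)$.

\begin{Thm}{\rm(see Theorems \ref{generation}, \ref{closed} and \ref{points})}
Let $A$ be a string algebra over an algebraically closed field.
\begin{itemize}
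\item[(1)] Every definable subcategory is generated by the modules $N_w$ and $M(B,V)$ which it contains.
\item[(2)] Definable subcategories correspond bijectively to pairs $(\Omega,(Z_B)_B)$ satisfying the conditions of Definition \ref{admissible}. Here $\Omega$ is a closed shift-invariant set of words and each $Z_B$ is a closed subset of the Ziegler spectrum of $\K$.
\item[(3)] An indecomposable pure-injective module is either isomorphic to some $M(B,V)$, or generates the same definable subcategory as some $N_w$.
\end{itemize}
\end{Thm}

The second application is to Prest's conjecture.

\begin{Thm}{\rm(see Theorems \ref{decidable} and \ref{biserial})}
Let $A$ be a special biserial algebra over a computable algebraically closed field. Then the first-order theory of $A$-modules is decidable.
\end{Thm}

This covers all $f_{ms}$-BGAs, the Gelfand-Ponomarev algebras, and the modular group algebras of dihedral $2$-groups. We do not classify the indecomposable pure-injective modules up to isomorphism, and we do not treat finite base fields.

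Several ingredients come from earlier work. The subfunctors which define cells are those of the functorial filtration method \cite{GP,R1,BR,CB2}. Their use in the study of the Ziegler spectrum is due to Prest and Puninski \cite{PP1,PP2} and Harland \cite{H}. The conditions in Definition \ref{admissible} extend those found in \cite{P2,R3} for the Kronecker algebra.

Section 2 reviews the background and introduces cell functors and band functors.

Section 3 proves the filtration theorem.

Section 4 classifies the definable subcategories.

Section 5 gives the decision procedure and returns to special biserial algebras and $f_{ms}$-BGAs.

\section{Cell functors and band functors}

Throughout, $k$ is an algebraically closed field, modules are left modules of arbitrary dimension, and paths are composed from right to left. Until Subsection 5.2, $A=kQ/I$ is a finite dimensional string algebra. We fix an integer $\ell\geq1$ such that all paths of length greater than $\ell$ lie in $I$.

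\subsection{Review on finitely presented functors}
\

Let $\F$ be the abelian category of finitely presented $k$-linear functors from $\mathrm{mod}A$ to vector spaces. Each $F\in\F$ is given by a pair of positive primitive (abbr. pp) formulas, and so can be evaluated on all modules. Subfunctors and subquotients are always taken in $\F$. For a vertex $i$ of $Q$, let $U_i$ be the functor sending a module to its space at $i$. We use the following facts from \cite[Chapters 1, 3, 5, 10, 12]{P3}.

\begin{itemize}
\item[(F1)] Evaluation at any module is exact on $\F$. A functor is zero if it vanishes on $\mathrm{mod}A$. Thus inclusions of subfunctors and isomorphisms can be tested on finite dimensional indecomposable modules.
\item[(F2)] Every subfunctor $\varphi$ of $F$ is generated by some $x\in F(X)$ with $X\in\mathrm{mod}A$, that is, $\varphi(N)=\{F(f)(x)\mid f\in\Hom(X,N)\}$. Every $F$ has a finite filtration by subquotients of the $U_i$.
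\item[(F3)] A {\it definable subcategory} is the class of modules on which a given set of functors vanishes. This gives an order-reversing bijection between Serre subcategories of $\F$ and definable subcategories. Write $\langle N\rangle$ for the definable subcategory generated by $N$. Every definable subcategory has this form, and is generated by its indecomposable pure-injective modules. The indecomposable pure-injective modules form the Ziegler spectrum $\Zg(A)$. The sets $\{N\mid F(N)\neq0\}$, with $F$ a subquotient of the forgetful functor, are a basis of its topology, and closed sets correspond to definable subcategories.
\item[(F4)] Every module in $\langle N\rangle$ is a pure submodule of an ultrapower of a direct power of $N$.
\end{itemize}

The statements in (F3) also hold over $\K$. The points of $\Zg(\K)$ are the modules $\K/(t-\lambda)^m$, the $\lambda$-Pr\"ufer and $\lambda$-adic modules (for $\lambda\in k^{*}$), and the generic module $k(t)$.

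Let $R=R^+/R^-$ be a subquotient of $F$. A subfunctor $\varphi$ of $F$ {\it induces} the subfunctor $\varphi_R=((\varphi\cap R^+)+R^-)/R^-$ of $R$. If $F$ has a finite filtration with factors $R_j$ and $\psi\subseteq\varphi\subseteq F$, then $\varphi/\psi$ has a filtration with factors $\varphi_{R_j}/\psi_{R_j}$.

\subsection{Review on string algebras}
\

A {\it word} is a finite or infinite walk in $Q$ which never backtracks and contains no path of $I$ in either direction. Its {\it positions} are the places at which it visits a vertex; they form an interval of integers. Words are identified up to translation and reversal. The letter read from a position $p$ to a neighbour $p'$ is {\it direct} if its arrow points to $p$, and {\it inverse} if its arrow points to $p'$. No word of positive length is symmetric under a reflection, as one sees by looking at the centre of the reflection.

As in \cite{BR}, divide the letters leaving each vertex into two {\it sides} $+$ and $-$. Each side has at most one direct and one inverse letter, and the two letters leaving a position of a word lie on different sides. Let $W_i^{\pm}$ be the set of finite or infinite half-words leaving $i$ on the side $\pm$, including the trivial one. Order it lexicographically, with
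$$\text{direct letter}\ <\ \text{end of the word}\ <\ \text{inverse letter}.$$
For a finite half-word $v$, the {\it cylinder} $[v]$ consists of the half-words beginning with $v$. It is an interval whose least and greatest elements have length at most $|v|+\ell$. The cylinders and the finite singletons $\{v\}$ are called {\it basic intervals}. They form a clopen basis of a compact topology on $W_i^\pm$.

A position $p$ of a word $w$ gives a {\it pointed word} $(w,p)=(u,v)\in W_i^-\times W_i^+$. We call $u$ the {\it left word} and $v$ the {\it right word} of $p$. The pointed words form a compact space, partially ordered componentwise. A {\it shift} moves the base point to a neighbouring position.

The string module $M(w)$ has a basis $(e_p)$ indexed by the positions of $w$. A word is {\it periodic} if it is infinite in both directions and invariant under a nonzero translation. Let $\omega$ be a periodic word pointed at $0$, with least period $b$. Its first $b$ letters to the right form a {\it band} $B$. Let $t$ act on $M(\omega)$ by $te_p=e_{p+b}$, and put
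$$M(B,V)=M(\omega)\otimes_{\K}V.$$
Rotating or reversing $B$ gives the same modules, up to replacing $t$ by $t^{-1}$. Two bands are called {\it equivalent} if they are related in this way.

\begin{Def}
Let $w$ be a word other than $\omega$. A $B$-segment of $w$ is a maximal common subword of $w$ and $\omega$ of length at least $b$, oriented as in $\omega$. At a finite end of the segment, compare the half-words of $w$ and $\omega$ which lead outwards. The end is upper if that of $w$ is greater, and lower otherwise. The segment has upper type if it has two upper ends, lower type if it has two lower ends, and mixed type in all other cases.
\end{Def}

An infinite segment has exactly one finite end, so it has mixed type. For a non-periodic word $w$, let $N_w$ be the module between $M(w)$ and $\prod_p ke_p$ in which infinite support is allowed exactly along the infinite segments whose finite end is upper. We call the modules $N_w$ and $M(B,V)$, with $V\neq0$, {\it standard}. Their {\it coefficient spaces} are $k$ and $V$ respectively. We need three known results.

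\begin{itemize}
\item[(S1)] Every finite dimensional indecomposable module is standard \cite{BR}.
\item[(S2)] For each finite $v\in W_i^\pm$ there are subfunctors $[\leq v]$ and $[<v]$ of $U_i$. On a standard module they consist of the vectors supported on the positions whose half-word on that side is $\leq v$, respectively $<v$ (see \cite[Section 8]{CB2}). They are built from images and preimages under arrows, so the computation for $M(w)$ applies without change to $N_w$.
\item[(S3)] Let $X$, $Y$ be finite dimensional standard modules with words $z$, $w$. Positions $j$ of $z$ and $p$ of $w$ at the same vertex extend to a maximal common subword, called their {\it overlap}. It is {\it admissible} if $(z,j)\geq(w,p)$. A finite admissible overlap and a linear map $f$ between the coefficient spaces define a {\it graph map} $X\to Y$. If $z$ is finite, it sends $e_{j'}\otimes x$ to $e_{p'}\otimes f(x)$ when $j'$ is matched with $p'$, and to $0$ when $j'$ is outside the overlap. If $z$ has period $b$, one sums over all the expressions $e_{j'+sb}\otimes t^{-s}x$ of $e_{j'}\otimes x$. The space $\Hom(X,Y)$ is spanned by graph maps and, for equal bands, by the maps induced by $\K$-linear maps \cite{CB1,K}.
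\end{itemize}

\subsection{Cell functors}

\begin{Def}
A cell is a product $J^-\times J^+\subseteq W_i^-\times W_i^+$ of basic intervals. Let $u_0,u_1$ be the least and greatest elements of $J^-$, and $v_0,v_1$ those of $J^+$. The associated cell functor is $R=R^+/R^-$, where
$$R^+=[\leq u_1]\cap[\leq v_1],\qquad R^-=([<u_0]\cap[\leq v_1])+([\leq u_1]\cap[<v_0]).$$
\end{Def}

We use the same letter for a cell and its functor. By (S2), the value of $R$ on a standard module consists of the vectors supported on the positions whose pointed words lie in $R$. A subfunctor of $R$ is {\it coordinate} if there is a clopen set such that, on every finite dimensional standard module, it consists of the vectors supported on the positions in that set.

The basic intervals of {\it radius} $\rho$ are the cylinders $[v]$ with $|v|=\rho$ and the singletons $\{v\}$ with $|v|<\rho$. They partition $W_i^\pm$. Their products are the cells of radius $\rho$.

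\begin{Lem}\label{cells}
Let $R$ be a cell.
\begin{itemize}
\item[(1)] Partition both factors of $R$ into basic intervals, and list the resulting cells in any order refining the product order. Then $R$ has a filtration by coordinate subfunctors whose factors are these cell functors, in this order.
\item[(2)] If $\psi\subseteq\varphi$ are coordinate subfunctors of $R$, then $\varphi/\psi$ has a finite filtration by cell functors.
\item[(3)] Let $R'$ be obtained from $R$ by moving the base point across one of the letters prescribed by $R$. Then the corresponding arrow induces an isomorphism between $R$ and $R'$.
\end{itemize}
\end{Lem}

\begin{proof}
(1) Take the successive sums of the images of the functors $R_j^+$ attached to the small cells $R_j$, and apply (F1).

(2) Choose the partition so fine that both clopen sets are unions of small cells. On each small cell, $\varphi$ and $\psi$ induce zero or everything.

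(3) Say the arrow $\alpha$ points from the base point of $R$ to that of $R'$. On a standard module it sends $e_p$ to zero or to a neighbouring basis vector. In the second case, one letter is removed from one half-word and added to the other. This preserves the property of lying in, or below, the relevant interval. So $\alpha$ maps $R^{\pm}$ into $R'^{\pm}$. It matches the positions in $R$ bijectively with those in $R'$, and (F1) applies.
\end{proof}

For a module $N$, let $\Omega(N)$ be the set of pointed words $x$ such that $R(N)\neq0$ for every cell $R$ containing $x$. It depends only on $\langle N\rangle$.

\begin{Lem}\label{omega}
The set $\Omega(N)$ is closed and shift-invariant. A cell $R$ satisfies $R(N)\neq0$ if and only if it meets $\Omega(N)$.
\end{Lem}

\begin{proof}
The complement of $\Omega(N)$ is a union of cells, so it is open. Shift-invariance follows from Lemma \ref{cells} (1) and (3). If $R(N)\neq0$, repeated subdivision gives nested cells of increasing radius which are nonzero on $N$. Each contains a pointed word, by (F1). Their intersection is a point of $\Omega(N)$.
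\end{proof}

Because of shift-invariance, we may also say that an unpointed word belongs to $\Omega(N)$.

\subsection{Stretches and band functors}
\

Fix a periodic pointed word $\omega=(\omega^-,\omega^+)$ with band $B$ of length $b$. A {\it periodic cell} is a cell $P=[u]\times[v]$ containing $\omega$, with $|v|\geq b$. We have $P(M(B,V))=V$.

Let $w$ be another word. Every position of $w$ in $P$ lies in a $B$-segment. Those which lie in one segment form a {\it stretch}: a sequence of positions at consecutive distances $b$. A stretch has the ends and the type of its segment, and its {\it length} is its number of positions. For a finite stretch we denote the basis vectors by $e_1,\dots,e_r$, from left to right.

Extending $v$ along $\omega$ by $b$ letters gives a cell $P'$, which is a subquotient $D'/K'$ of $P$. Extending $u$ instead gives $P''=D''/K''$. By Lemma \ref{cells} (3), $P'\cong P''$. Define a linear relation on $P$ by
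$$t=\{(x,y)\in D'\times D''\mid x\text{ and }y\text{ correspond under }P'\cong P''\}.$$
On $M(B,V)$ this is the graph of $t:V\to V$. On any other standard module it decomposes as a direct sum over the stretches, tensored with the coefficient space. (For a band module, stretches are taken modulo its period. Along a completed end of $N_w$, the direct sum is replaced by a product.) On a finite stretch, $t$ is spanned by the pairs $(e_j,e_{j+1})$, together with $(0,e_1)$ if the left end is lower and $(e_r,0)$ if the right end is lower.

A {\it chain of length $m$} for a linear relation $t$ is a sequence $x=(x_0,\dots,x_m)$ with $(x_j,x_{j+1})\in t$ for all $j$. For a polynomial $a=\sum a_jt^j$ of degree at most $m$, put $a(x)=\sum a_jx_j$.

\begin{Def}
A normal formula $\pi$ consists of polynomials $q$ and $f_1,h_1,\dots,f_s,h_s$, where $q=0$ or $q(0)\neq0$, and where $f_j(0)\neq0$ and $\deg h_j<\deg f_j$. Its value on a linear relation is the sum of the subspaces
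$$\{q(x)\mid x\text{ a chain of length }\deg q\},$$
$$\{h_j(x)\mid x\text{ a chain of length }\deg f_j\text{ with }f_j(x)=0\},$$
the first being omitted if $q=0$. We write $g$ for the least common multiple of the polynomials $f_j/\gcd(f_j,h_j)$.
\end{Def}

On a $\K$-module, $\pi(V)=qV+\sum h_j\ker f_j$. By the structure theorem for finitely generated $\K$-modules, every pp formula in one variable over $\K$ is equivalent to a normal formula. A normal formula also defines a subfunctor of $P$, again denoted by $\pi$, whose values can be computed stretch by stretch. Put
\begin{gather*}
L(\text{upper})=\{\text{all adic modules}\},\qquad L(\text{lower})=\{\text{all Pr\"ufer modules}\},\\
L(\text{mixed})=\{k(t)\}.
\end{gather*}

\begin{Lem}\label{table}
\begin{itemize}
\item[(1)] If $q\neq0$, then $\pi$ is everything on stretches of mixed or lower type. On an upper stretch, identified with the polynomials of degree less than $r$, it consists of the multiples of $q$.
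\item[(2)] If $q=0$, then $\pi$ is zero on stretches of mixed or upper type. On a lower stretch, it consists of the restrictions of the sequences in $k^{\mathbb{Z}}$ killed by $g(t)$, and it has dimension $\min(r,\deg g)$.
\item[(3)] Suppose that $\pi'(V)\subseteq\pi(V)$ for all $\K$-modules $V$. Then $\pi'\subseteq\pi$ as subfunctors of $P$. If $\pi$ and $\pi'$ agree on $L(\theta)$, they agree on all stretches of type $\theta$. Otherwise they differ on all sufficiently long stretches of type $\theta$, including the infinite ones.
\end{itemize}
\end{Lem}

\begin{proof}
On a mixed stretch, $t$ or $t^{-1}$ is the graph of an operator $s$, and the space is a $k[[s]]$-module. For infinite stretches this is ensured by the definition of $N_w$. The extreme coefficients of $q$ and of $f_j$ are nonzero, so these polynomials act invertibly. On an upper stretch, $t$ is multiplication by $t$ wherever it is defined. On a lower stretch, a chain of length $m$ is given by a sequence $(\xi_j)_{1-m\leq j\leq r}$, through $x_i=\sum_{j=1}^r\xi_{j-i}e_j$. Then $f_j(x)=0$ is a linear recurrence whose solutions extend uniquely to $\mathbb{Z}$. This proves (1) and (2).

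For (3), note that $\pi(V)=qV$ on adic modules and on $k(t)$. On a Pr\"ufer module, $\pi(V)=V$ if $q\neq0$, and $\pi(V)=\ker g$ if $q=0$. So the hypothesis gives $q\mid q'$, and also $g'\mid g$ if $q=0$. Now compare with (1) and (2).
\end{proof}

\begin{Def}
In the situation of Lemma \ref{table} $(3)$, the subquotient $\pi/\pi'$ of $P$ is called a band functor for $B$.
\end{Def}

\section{Filtrations of finitely presented functors}

In this section we filter $U_i$ by right words and determine what an arbitrary subfunctor induces on the factors. A {\it strip of level $n$} is a cell $W_i^-\times J$, where $J$ is a basic interval of radius $n$. The strips of level $n$ are the factors of a filtration of $U_i$.

\subsection{Subfunctors induced on a strip}

\begin{Lem}\label{strip}
Let $\varphi\subseteq U_i$ be generated by $x\in X$. Let $C\geq\dim X+3\ell+1$ and $n\geq2C$, and let $S=W_i^-\times J$ be a strip of level $n$.
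\begin{itemize}
\item[(1)] Suppose that $J$ is a singleton $\{v\}$ with $|v|<n$, or a cylinder $[c]$ where $c$ has no period at most $C$. Then $\varphi_S$ is coordinate.
\item[(2)] Otherwise $S$ is a periodic cell for a band $B$ of length at most $C$, and $\varphi_S$ is generated by two elements $y_0\in S(M(z))$ and $y_1\in S(M(B,V_1))$. Here $z$ is a finite word, $y_0$ is supported on one stretch, and $V_1$ is finite dimensional.
\end{itemize}
\end{Lem}

\begin{proof}
We first note that a basis vector $e_j\in S(M(z))$, with $z$ finite, generates a coordinate subfunctor. Indeed, by (S3) the corresponding clopen set consists of the pointed words in $S$ which are at most $(z,j)$.

Let $J$ be a finite singleton (compare \cite{PP1}). Then $S$ vanishes on band modules, so $\varphi_S$ is a finite sum of subfunctors generated by elements $y=\sum c_je_j\in S(M(z))$. The pointed words of these positions $j$ are distinct and totally ordered. Let $j_0$ be the largest with $c_{j_0}\neq0$. There are non-invertible graph maps sending $e_{j_0}$ to each smaller $e_j$. Since $\mathrm{End}\,M(z)$ is local, an automorphism sends $e_{j_0}$ to $y$. So $y$ generates a coordinate subfunctor, and $\varphi_S$ is coordinate.

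Now let $J=[c]$ with $|c|=n$, and let $\bar c$ be the greatest element of $J$.

\medskip
{\it Step 1: A generator of $\varphi\cap[\leq\bar c]$.}

Let $u$ be the greatest left word such that $(u,\bar c)$ is a pointed word. It consists of at most $\ell$ inverse letters. Let $M$ be the string module of $(u,\bar c)$, with $e_0$ at the base point. A right word $v\leq\bar c$ begins with the initial run of direct letters of $\bar c$. Hence any relation which prevents extending $u$ by an inverse letter also does so for $v$. Thus every pointed word with right word $v\leq\bar c$ is at most $(u,\bar c)$. By (S3), $e_0$ generates $[\leq\bar c]$.

It follows that $\varphi\cap[\leq\bar c]$ is generated by the image $y$ of $x$ in the pushout
$$Y=(X\oplus M)/A(x-e_0).$$
So $\varphi_S$ is generated by the class of $y$ in $S(Y)$. Note that $\dim Y\leq\dim X+n+2\ell+1$.

\medskip
{\it Step 2: The module $Y$ has a long string summand.}

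The submodule $Ae_0$ of $M$ is supported within distance $\ell$ of the base point. So the projection $M\to M/Ae_0$ does not affect the last position on the right, or the $n-\ell-1$ letters before it. Let $R$ be the cell which prescribes these letters on one side and the trivial word on the other. The last basis vector has nonzero class in both $R(M)$ and $R(M/Ae_0)$. The projection factors through $Y$, so $R(Y)\neq0$.

Since $R$ vanishes on band modules, we obtain $Y=M(z)\oplus Y'$ with $\dim M(z)\geq n-\ell$. Hence $\dim Y'\leq C$ and $|z|\leq n+C$.

\medskip
{\it Step 3: Counting the occurrences of $c$.}

Two occurrences of $c$ in $z$ overlap, and they are displaced by at most $C$. They cannot have opposite directions, because their common part would then be symmetric under a reflection. So if there are two, then $c$ has a period at most $C$. The string summands of $Y'$ are too short to contain $c$. If a band summand of $Y'$ contains $c$, then again $c$ has a period at most $C$.

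If $c$ has no such period, then $S(Y)$ is zero or is spanned by one basis vector of $M(z)$. This proves (1).

Otherwise, let $b\leq C$ be the least period of $c$. Since $n\geq b+\ell+1$, repeating the first $b$ letters of $c$ gives a periodic word, with band $B$ say. Since $n\geq2C$, every period of $c$ which is at most $C$ is a multiple of $b$, by the theorem of Fine and Wilf. Therefore all occurrences of $c$ in $z$ lie in one stretch, and every band summand of $Y'$ containing $c$ belongs to $B$. This proves (2).
\end{proof}

\subsection{Periodic strips}
\

Let $S$ be the strip of level $n$ containing the periodic pointed word $\omega$, with band $B$ of length $b\leq n$. For $d\geq1$, let $P(\omega,n,d)$ be the periodic cell which prescribes $db$ letters on the left and $n+db$ letters on the right. Its stretches are obtained from those of $S$ by deleting $d$ positions at each end.

Write $P=P(\omega,n,d)$, and let $S^0\subseteq S^1$ be the images of $P^-\subseteq P^+$ in $S$. Thus $S^1/S^0\cong P$. On a stretch of $S$ of length greater than $2d$, the subspace $S^0$ is spanned by the $d$ positions at each lower end, and $S^1$ omits the $d$ positions at each upper end. By Lemma \ref{cells} (1), we can filter $S^0$ and $S/S^1$ by cells of radius $n+(d+1)b$. Fix such filtrations, and call their factors the {\it outer cells}.

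\begin{Lem}\label{periodic}
Let $\chi\subseteq S$ be generated by $y_0$ and $y_1$ as in Lemma \ref{strip} $(2)$. There is a normal formula $\pi$ such that, for all large $d$, the subfunctor $\chi$ induces $\pi$ on $P(\omega,n,d)$ and a coordinate subfunctor on each outer cell.
\end{Lem}

\begin{proof}
Write $V_1=\bigoplus k[t]/(f_j)$, and write $y_1\in V_1$ as $(h_j)_j$. If $y_0\neq0$, number the positions of its stretch so that $y_0=\sum_{j=0}^mc_je_j$ with $c_0c_m\neq0$. Call $y_0$ {\it free} if it is nonzero and its stretch has upper type. Put $q=\sum c_jt^j$ if $y_0$ is free, and $q=0$ otherwise. These polynomials define $\pi$.

\medskip
{\it Step 1: The values of $\chi$ on finite dimensional standard modules.}

We apply (S3). A graph map contributes only if it matches a position in the support of $y_0$ or $y_1$ with a position in $S$. The overlap then runs along the $B$-segment of that position.

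On $M(B,V)$, such an overlap with $z$ is admissible exactly when $y_0$ is free, and $y_1$ contributes only through $\K$-linear maps. Hence $\chi(M(B,V))=\pi(V)$.

On any other standard module, $\chi$ is a direct sum over the stretches $\sigma$ of subspaces $\chi_\sigma$, tensored with the coefficient space. Let $\sigma$ have basis $e_1,\dots,e_r$. The element $y_1$ contributes a subspace $T_\sigma$. It is zero unless $\sigma$ has lower type. In that case it consists of the vectors $\sum f(t^{-j}y_1)e_j$ with $f\in V_1^*$, which are the restrictions of the sequences killed by $g(t)$. The element $y_0$ contributes the vectors
$$y(a)=\sum_{j=0}^m c_je_{a+j}\qquad(1-m\leq a\leq r),$$
where $e_p=0$ for $p\notin[1,r]$, and where $a$ is required to give an admissible overlap.

Admissibility consists of an inequality between left words and one between right words. The lexicographic order gives the following facts about the left inequality, for a constant $d_0>m$ depending only on $z$ and $y_0$.
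\begin{itemize}
\item[(a)] It always holds if the stretch of $y_0$ is upper at the left and $\sigma$ is lower at the left. It never holds in the opposite situation.
\item[(b)] For $a\geq d_0-m$, it holds if and only if the stretch of $y_0$ is upper at the left.
\item[(c)] For $a<d_0-m$, it depends only on $a$ and on a bounded neighbourhood of the first position of $\sigma$.
\item[(d)] If $\sigma$ is upper at the left, it implies $a\geq1$.
\end{itemize}
Here (b) holds because $z$ leaves $\omega$ first, and (d) holds because for $a\leq0$ the target word leaves $\omega$ first. The same facts hold on the right, with $r+1-a-m$ in place of $a$. From now on let $d\geq d_0$.

\medskip
{\it Step 2: The subfunctor induced on $P$.}

Only stretches with $r>2d$ matter. Suppose that $y_0$ is not free. By (a) and (b), every admissible $y(a)$ is supported on the $d_0$ positions at a lower end of $\sigma$, so it lies in $S^0$. The induced subspace is therefore the restriction of $T_\sigma$.

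Suppose that $y_0$ is free. If $\sigma$ has upper type, then by (d) no admissible $y(a)$ is truncated, so $\chi_\sigma$ consists of multiples of $q$. By (b), it contains all multiples of $q$ supported on $[d+1,r-d]$. If the right end of $\sigma$ is lower, then all $a>d$ are admissible. Since $c_0\neq0$, the corresponding vectors $y(a)$ span $e_{d+1},\dots,e_r$. The case of a lower left end is symmetric, using $c_m\neq0$. So for these stretches the induced subspace is everything.

In all cases we have found the value of $\pi$ given in Lemma \ref{table}. By (F1), $\chi_P=\pi$.

\medskip
{\it Step 3: The subfunctors induced on the outer cells.}

An outer cell $R$ prescribes the distance from its base point to an end of the segment. So it vanishes on $M(B,V)$, and it contains at most one position of each stretch. By Step 1, $\chi_R$ is spanned by some of the positions in $R$. It remains to show that whether a position $p$ is among them depends only on a bounded neighbourhood of $p$.

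For stretches with $r\leq2d+2d_0+\deg g$, a bounded neighbourhood of $p$ determines $\chi_\sigma$ and the cells of all positions of $\sigma$. So the assertion holds for them.

Consider a longer stretch. If $y_0$ is not free, then $\chi_\sigma\subseteq S^1$. Moreover, $\chi_\sigma\cap S^0$ is spanned by the admissible $y(a)$, because a nonzero element of $T_\sigma$ cannot vanish on $\deg g$ consecutive positions. If $y_0$ is free, then $\chi_\sigma$ contains $S^0$ by Step 2, and its image in $S/S^1$ is spanned by the images of the admissible $y(a)$.

In both cases, each nonzero spanning vector in $S^0$ or $S/S^1$ is supported at a single end of $\sigma$. By (b) and (c), its admissibility is decided near that end. Thus the subspaces induced on $S^0$ and on $S/S^1$ are direct sums of a left part and a right part, each determined by a bounded neighbourhood of its own end. The assertion follows.
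\end{proof}

\subsection{The filtration theorem}

\begin{Thm}\label{filtration}
Every $F\in\F$ has a finite filtration whose factors are cell functors or band functors.

More precisely, let $F=\varphi/\psi$ with $\psi\subseteq\varphi\subseteq U_i$. There is a constant $C$ with the following property. For every $n\geq2C$ and every sufficiently large $d$ (depending on $n$), $F$ has a finite filtration in which each factor is a cell functor or the band functor induced on $P(\omega,n,d)$, for some $\omega$ of period at most $C$.
\end{Thm}

\begin{proof}
By (F2) it suffices to prove the second statement. Choose $C$ as in Lemma \ref{strip} for both $\varphi$ and $\psi$. Filter $U_i$ by the strips of level $n$, and refine each strip occurring in Lemma \ref{strip} (2) as in Subsection 3.2. By Lemmas \ref{strip} and \ref{periodic}, $\varphi$ and $\psi$ induce normal formulas on the cells $P(\omega,n,d)$ and coordinate subfunctors on all other factors. Now apply Lemma \ref{cells} (2).
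\end{proof}

\section{Definable subcategories over string algebras}

\subsection{Definable subcategories and the Ziegler spectrum: the main statements}

\begin{Thm}\label{generation}
Let $N$ be an $A$-module.
\begin{itemize}
\item[(1)] For a non-periodic word $w$, we have $N_w\in\langle N\rangle$ if and only if $w\in\Omega(N)$.
\item[(2)] If $F\in\F$ and $F(N)\neq0$, then $F$ is nonzero on a module in $\langle N\rangle$ of the form $N_w$, or of the form $M(B,V)$ with $V\in\Zg(\K)$.
\end{itemize}
\end{Thm}

\begin{Def}\label{admissible}
Let $B$ run through a set of representatives of the equivalence classes of bands. A compatible pair $(\Omega,(Z_B)_B)$ consists of a closed shift-invariant set $\Omega$ of pointed words and closed subsets $Z_B$ of $\Zg(\K)$, such that
\begin{itemize}
\item[$(c1)$] $Z_B$ is nonempty if and only if the periodic word of $B$ belongs to $\Omega$;
\item[$(c2)$] if there is no finite bound on the lengths of the $B$-segments of type $\theta$ in the words of $\Omega$, then $L(\theta)\subseteq Z_B$.
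\end{itemize}
\end{Def}

\begin{Thm}\label{closed}
There is a bijection between the definable subcategories of $\mathrm{Mod}A$ and the compatible pairs. It sends $\X=\langle N\rangle$ to the pair given by $\Omega=\Omega(N)$ and $Z_B=\{V\in\Zg(\K)\mid M(B,V)\in\X\}$.
\end{Thm}

\begin{Thm}\label{points}
Let $N$ be an indecomposable pure-injective module. Then either $N\cong M(B,V)$ for some band $B$ and some $V$, or $\langle N\rangle=\langle N_w\rangle$ for some non-periodic word $w$. Moreover, $\langle N_w\rangle=\langle N_{w'}\rangle$ if and only if the shift orbits of $w$ and $w'$ have the same closure.
\end{Thm}

\subsection{Proofs of the main statements}

\begin{Lem}\label{subquotient}
Let $F=\pi/\pi'$ be a band functor on the periodic cell $P$. Suppose that $F$ is nonzero on a stretch $\sigma$ of a word $w$. Then some subquotient of $F$ is isomorphic to the functor of a cell containing a position of $w$.
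\end{Lem}

\begin{proof}
Suppose first that $\sigma$ is finite. Filter $P$ by cells whose radius exceeds the length of the segment of $\sigma$, listed lexicographically with right words first. On one of these cells $R$, containing a position $p$ of $\sigma$, the formula $\pi$ induces $e_p$ and $\pi'$ does not.

Let $\sigma'$ be any stretch with a position $p'$ in $R$. Then $\sigma'$ has the same length and the same kinds of ends as $\sigma$, and $p'$ occupies the same place as $p$. The positions of $\sigma'$ are ordered in the filtration by their right words, hence in the same way as those of $\sigma$. So $\pi$ induces $e_{p'}$ and $\pi'$ does not. By (F1), $\pi_R=R$ and $\pi'_R=0$.

Suppose now that $\sigma$ is infinite, say to the right; the other case is symmetric. By Lemma \ref{table}, $q\neq0$ and $q'=0$. Let $H=K''$ if the left end of $\sigma$ is lower, and $H=P/D''$ if it is upper. Then $H$ is spanned by the first positions of the stretches with that kind of left end. By Lemma \ref{table}, on stretches longer than $\deg q+\deg g'$, the formula $\pi$ induces all of $H$ and $\pi'$ induces zero. A sufficiently small cell $R$ around the first position of $\sigma$ is a subquotient of $H$ which meets only such stretches. Hence $R$ is a subquotient of $F$.
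\end{proof}

Let $\X_B$ be the definable subcategory generated by all the modules $M(B,V)$.

\begin{Lem}\label{summand}
Every pure-injective module in $\X_B$ is isomorphic to some $M(B,V)$.
\end{Lem}

\begin{proof}
The functor $M(B,-)$ commutes with direct sums, products and ultraproducts. By (F4), it suffices to show that a direct summand of $M(B,V)$ has the required form.

An endomorphism $f$ of $M(B,V)$ induces a linear endomorphism of $V$ on a small cell around each position. By Lemma \ref{cells} (3), these endomorphisms coincide and commute with $t$. We obtain a ring homomorphism
$$\mathrm{End}_A\,M(B,V)\to\mathrm{End}_{\K}V,\qquad f\mapsto\bar f,$$
which is split by $M(B,-)$. Its kernel acts as zero on the factors of a finite filtration, so it is nilpotent. Hence an idempotent $f$ is conjugate to $M(B,\bar f)$.
\end{proof}

\begin{Lem}\label{band}
Let $\psi\subseteq\varphi\subseteq U_i$, and let $\omega$ be a periodic pointed word at $i$ with band $B$. Suppose that for infinitely many $n$ there are infinitely many $d$ such that the subfunctors induced by $\varphi$ and $\psi$ on $P(\omega,n,d)$ differ on $N$. Then $\varphi/\psi$ is nonzero on some $M(B,V)\in\langle N\rangle$ with $V\in\Zg(\K)$.
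\end{Lem}

\begin{proof}
Assume that $\varphi/\psi$ vanishes on $\langle N\rangle\cap\X_B$. By (F3), it lies in the join of the Serre subcategories corresponding to $\langle N\rangle$ and $\X_B$. So there is a chain
$$\psi=\chi_0\subseteq\chi_1\subseteq\dots\subseteq\chi_s=\varphi$$
in which each factor vanishes on $N$ or on $\X_B$.

By Lemmas \ref{strip} and \ref{periodic}, for large $n$ and then large $d$, every $\chi_j$ induces a normal formula $\pi_j$ on $P(\omega,n,d)$. If $\chi_{j+1}/\chi_j$ vanishes on $\X_B$, then $\pi_j(V)=\pi_{j+1}(V)$ for all $V$. In that case $\pi_j=\pi_{j+1}$ as subfunctors, by Lemma \ref{table} (3). If instead the factor vanishes on $N$, then $\pi_j$ and $\pi_{j+1}$ agree on $N$. Therefore $\pi_0$ and $\pi_s$ agree on $N$, which contradicts the hypothesis.

So $\varphi/\psi$ is nonzero on a pure-injective module in $\langle N\rangle\cap\X_B$. By Lemma \ref{summand}, this module is some $M(B,V')$. For every $G\in\F$, the functor $G(M(B,-))$ is given by a pair of pp formulas over $\K$. Hence there is an indecomposable pure-injective $V\in\langle V'\rangle$ such that $\varphi/\psi$ is nonzero on $M(B,V)$, and $M(B,V)\in\langle M(B,V')\rangle\subseteq\langle N\rangle$.
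\end{proof}

If $\omega\in\Omega(N)$ and $R$ is a cell containing $\omega$, then Lemma \ref{band} applies to $R^-\subseteq R^+$. Indeed, these induce zero and everything on $P(\omega,n,d)$ when $n$ and $d$ are large.

\begin{proof}[{\bf Proof of Theorem \ref{generation}}]
(1) If $N_w\in\langle N\rangle$, then $w\in\Omega(N_w)\subseteq\Omega(N)$. Conversely, let $w\in\Omega(N)$ and suppose that $G(N_w)\neq0$. By Theorem \ref{filtration} and Lemma \ref{subquotient}, $G$ has a subquotient which is the functor of a cell containing a position of $w$. By Lemma \ref{omega}, $G(N)\neq0$. Thus $N_w\in\langle N\rangle$.

(2) We may assume that $F=\varphi/\psi$ with $\psi\subseteq\varphi\subseteq U_i$. Suppose that some cell functor $R$ is a subquotient of $F$ and is nonzero on $N$. Choose a pointed word in $R\cap\Omega(N)$. If it is non-periodic, apply (1). If it is periodic, apply Lemma \ref{band} to $R^-\subseteq R^+$.

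If there is no such $R$, then in each filtration given by Theorem \ref{filtration} some band functor is nonzero on $N$. Only finitely many $\omega$ have period at most $C$. So one of them satisfies the hypothesis of Lemma \ref{band}.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{closed}}]
\

\medskip
{\it Step 1: The pair attached to $\X=\langle N\rangle$ is compatible and determines $\X$.}

It determines $\X$ by Theorem \ref{generation}. The set $\Omega$ is closed and shift-invariant by Lemma \ref{omega}. Each $Z_B$ is closed, since it is defined by the vanishing of pairs of pp formulas. Condition $(c1)$ follows from the observation after Lemma \ref{band}.

Assume the hypothesis of $(c2)$. Then the periodic word $\omega$ of $B$ belongs to $\Omega$, as $\Omega$ is closed. Let $V\in L(\theta)$, and let $G$ be a cell functor or a band functor with $G(M(B,V))\neq0$. By Theorem \ref{filtration}, it suffices to show that $G(N)\neq0$.

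If $G$ is a cell functor, then its cell contains a position of $\omega$, and we are done. If $G$ is a band functor for a band not equivalent to $B$, then it is nonzero on a stretch of $\omega$. If $G$ is a band functor for a band equivalent to $B$, then by Lemma \ref{table} (3) it is nonzero on all long stretches of type $\theta$. In the last two cases $G$ is nonzero on a stretch of a word in $\Omega$, so $G(N)\neq0$ by Lemma \ref{subquotient}.

\medskip
{\it Step 2: Every compatible pair occurs.}

Let $\X$ be generated by the modules $N_w$ with $w\in\Omega$ and the modules $M(B,V)$ with $V\in Z_B$. By $(c1)$, a cell is nonzero on $\X$ if and only if it meets $\Omega$. So the set of words attached to $\X$ is $\Omega$.

Let $V\in\Zg(\K)\setminus Z_B$. We have to show that $M(B,V)\notin\X$. Choose normal formulas $\pi'\subseteq\pi$ which differ on $V$ and agree on $Z_B$. Call a type $\theta$ {\it bounded} if the $B$-segments of type $\theta$ in the words of $\Omega$ have bounded length. Take a periodic cell for $B$ which prescribes more letters than there are in any of the segments of bounded type, and let $G=\pi/\pi'$ be the band functor on this cell.

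Every stretch of this cell in a word of $\Omega$ has an unbounded type $\theta$. Then $L(\theta)\subseteq Z_B$ by $(c2)$, so $G$ vanishes on the stretch by Lemma \ref{table} (3). Also $G(M(B,V'))=0$ for $V'\in Z_B$. Thus $G$ vanishes on all generators of $\X$, whereas $G(M(B,V))\neq0$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{points}}]
The last assertion follows from Theorem \ref{generation} (1), because $\Omega(N_w)$ is the closure of the shift orbit of $w$. For the first assertion we use the following observation.

$(*)$ If $F_1(N)\neq0$ and $F_2(N)\neq0$, then $F_1$ and $F_2$ are both nonzero on some standard module in $\langle N\rangle$.

Indeed, $N$ is a point of $\Zg(A)$. So there is a functor $F$ with $F(N)\neq0$ whose open set is contained in those of $F_1$ and $F_2$. By (F3), $F(M)\neq0$ implies $F_1(M)\neq0\neq F_2(M)$ for every module $M$. Now apply Theorem \ref{generation} (2) to $F$.

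Put $\Omega=\Omega(N)$. For a cell $R$ meeting $\Omega$, the points of $\Omega$ which have a shift in $R$ form an open subset of $\Omega$. This subset is dense by $(*)$. There are countably many cells, so by Baire's theorem some $w\in\Omega$ has a dense shift orbit.

If $w$ is periodic with band $B$, then $N\in\X_B$ by Theorem \ref{generation}, and Lemma \ref{summand} applies. Suppose that $w$ is non-periodic. Then $N_w\in\langle N\rangle$. Let $G$ be a cell functor or a band functor with $G(N)\neq0$; we must show that $G(N_w)\neq0$. For a cell functor this follows from density. For a band functor with band $B$, choose a cell $R$ which contains a position of $w$ and no position of the periodic word of $B$. Applying $(*)$ to $G$ and $R$, we see that $G$ is nonzero on a stretch of a word in $\Omega$. Lemma \ref{subquotient} now reduces the claim to the case of a cell functor.
\end{proof}

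\section{Decidability and fractional Brauer graph algebras of type MS}

In the statements on decidability we assume that $k$ is computable, for example $\overline{\mathbb{Q}}$ or $\overline{\mathbb{F}}_p$. The {\it theory of $A$-modules} is the set of first-order sentences which hold in all $A$-modules, in the language with addition and one function symbol for each element of $A$.

\subsection{The decision procedure}

\begin{Thm}\label{decidable}
The theory of modules over a string algebra $A$ is decidable.
\end{Thm}

\begin{proof}
\

\medskip
{\it Step 1: Reduction to standard modules.}

We recall Ziegler's reduction (see \cite{Z} and \cite[Chapter 17]{P1}). By the theorem of Baur and Monk, every sentence is equivalent in all modules to a Boolean combination of conditions on the cardinalities $|F(N)|$. Such a combination can be found by enumerating proofs. Since $k$ is infinite, the only conditions needed are $F(N)=0$ and $F(N)\neq0$. Taking direct sums of functors and of modules, we are left with the following question: given $F,G\in\F$, is there a module $N$ with $F(N)\neq0$ and $G(N)=0$? By Theorem \ref{generation} (2), it suffices to consider the modules $N_w$ and $M(B,V)$ with $V\in\Zg(\K)$.

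\medskip
{\it Step 2: Computing the filtrations.}

Equality of two subfunctors given by pp formulas is decidable. One only has to test whether a finite dimensional generator of each satisfies the formula of the other, which is linear algebra. So we can search through all choices of $n$, $d$, subdivisions into cells and normal formulas, until we find filtrations of $F$ and $G$ as in the proof of Theorem \ref{filtration}. That theorem guarantees that the search terminates. Let $\mathscr{B}$ be the finite set of equivalence classes of bands which occur in the band functors found.

\medskip
{\it Step 3: The modules $M(B,V)$ with $B\in\mathscr{B}$.}

On these modules, a cell functor or a band functor for another band is either zero for all $V$ or nonzero for all $V\neq0$. Which case holds is read from the periodic word. The remaining factors have values $\pi(V)/\pi'(V)$, possibly with $t$ inverted.

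All $\lambda\in k^*$ which are not roots of the finitely many polynomials involved behave alike. For fixed $\lambda$, the length of $\pi(\K/(t-\lambda)^m)$ is an explicit function of $m$. It is affine as soon as $m$ exceeds the sum of the degrees of these polynomials. So only finitely many $V\in\Zg(\K)$ have to be tested, and each test is effective.

\medskip
{\it Step 4: All other standard modules.}

For these, the vanishing of each factor depends only on the word $w$. A cell functor is nonzero if and only if $w$ contains a prescribed finite subword, possibly at an end of $w$. By Lemma \ref{table}, a band functor is nonzero if and only if $w$ has a stretch whose length lies in a certain set depending on its type. For each type this set is computable, and it is finite or cofinite in $\{1,2,\dots,\infty\}$.

Encode words as sequences indexed by $\mathbb{Z}$ over a finite alphabet, padded with blanks. The conditions above are expressible in the monadic second-order language of $(\mathbb{Z},<)$. So are the conditions that the sequence encodes a word, and that it is not the periodic word of a band in $\mathscr{B}$. Thus the existence of a suitable word is expressed by a monadic second-order sentence, which we can write down. By B\"uchi's theorem \cite{Bu}, the monadic second-order theory of $(\mathbb{N},<)$ is decidable, and hence so is that of $(\mathbb{Z},<)$.
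\end{proof}

\subsection{Special biserial algebras and $f_{ms}$-BGAs}
\

Now let $A=kQ/I$ be special biserial. Let $T_1,\dots,T_s$ be its indecomposable projective-injective modules which are not uniserial, and let $\overline A$ be the quotient of $A$ by the sum of their socles. Then $\overline A$ is a string algebra (see \cite{SW} and \cite[Subsection 2.4]{LL}).

\begin{Thm}\label{biserial}
The definable subcategories of $\mathrm{Mod}A$ correspond bijectively to the choices of a compatible pair for $\overline A$ and a subset of $\{T_1,\dots,T_s\}$. If $k$ is computable, then the theory of $A$-modules is decidable.
\end{Thm}

\begin{proof}
Let $N$ be a module. Choose a maximal independent family of submodules of $N$, each isomorphic to some $T_j$. Their sum $T$ is injective, so $N=T\oplus\overline N$. Each $T_j$ has a simple socle and does not embed in $\overline N$. Hence $\overline N$ is an $\overline A$-module.

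It follows that $\Zg(A)$ is the disjoint union of the closed subset $\Zg(\overline A)$ and the closed points $T_j$. So the first assertion follows from Theorem \ref{closed}. It also follows that there is a module with $F(N)\neq0=G(N)$ if and only if there is one among the $T_j$ and the $\overline A$-modules. This is decidable by the proof of Theorem \ref{decidable}.
\end{proof}

Theorem \ref{biserial} applies to every $f_{ms}$-BGA. The cases of Theorem \ref{LL} can be recognized in the classification as follows.

\begin{Cor}
Let $E$ be a finite connected $f_{ms}$-BG. If $\Pi(E)$ is isomorphic to $\mathbb{Z}$, $\mathbb{Z}^2$ or $\langle a,b\mid a^2=b^2\rangle$, then $\mathrm{Mod}A_E$ has at most countably many definable subcategories of the form $\langle N_w\rangle$. Otherwise it has continuum many. In both cases, if $k$ is computable, the theory of $A_E$-modules is decidable.
\end{Cor}

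\begin{proof}
Form the finite directed graph whose vertices are the oriented words of length $\ell$ for $\overline{A_E}$, and whose edges are those of length $\ell+1$. Longer words correspond to paths in this graph. By Theorem \ref{LL} and \cite[Theorem 2.1]{ES}, the three groups occur exactly when there are finitely many bands. This happens exactly when no two different simple cycles of the graph meet. In that case there are only countably many words.

Otherwise, let $X$ and $Y$ be different simple cycles at a common vertex. For each infinite set $J\subseteq\mathbb{N}$, concatenate the paths $YX^j$, for $j\in J$ in increasing order, to a non-periodic word $w_J$. A word whose orbit has the same closure as that of $w_J$ has, up to reversal, the same oriented finite subwords. These subwords determine $J$. Now apply Theorem \ref{points}.
\end{proof}

\begin{Ex1}
Let $E$ be the Brauer graph consisting of one loop at a vertex of multiplicity $m\geq2$. Then
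$$A_E\cong k\langle x,y\rangle/(x^2,\ y^2,\ (xy)^m-(yx)^m),$$
which is not of polynomial growth. If $k$ has characteristic $2$ and $m$ is a power of $2$, this is the group algebra of the dihedral group of order $4m$ {\rm(see \cite{R1})}. Hence the theory of all representations of a dihedral $2$-group over $\overline{\mathbb{F}}_2$ is decidable.
\end{Ex1}

\end{document}
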